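\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\f}{\mathfrak f}
\newcommand{\q}{\mathfrak q}
\newcommand{\ep}{\varepsilon}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\DeclareMathOperator{\Is}{Is}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Groups elementarily equivalent to a finitely generated nilpotent group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe algebraically all groups elementarily equivalent to an arbitrary finitely generated nilpotent group. Abelian deformations, which account for all models in the free nilpotent case, do not suffice in general, and we identify the obstruction.
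\end{abstract}

\section{Introduction}

\subsection{The elementary classification problem}

Given a group $G$, one would like an algebraic description of all groups $H$ that satisfy the same first-order sentences as $G$, written $H\equiv G$. For abelian groups this was achieved by W.~Szmielew \cite{Sz}. A non-abelian group often interprets the ring $\Z$, and then the rings $R\equiv\Z$ have to be accepted as parameters of the answer. If $G$ is regularly bi-interpretable with $\Z$, they are the only parameters. This happens for free metabelian groups of finite rank at least two \cite{KM}. It already fails for the Heisenberg group $UT_3(\Z)$.

\subsection{Earlier work on nilpotent groups}

A.~Mal'cev \cite{Ma} interpreted $\Z$ in $UT_3(\Z)$. B.~Zilber \cite{Zi} found non-isomorphic, elementarily equivalent, finitely generated nilpotent groups. F.~Oger \cite{Og} proved that two finitely generated nilpotent groups $G,H$ are elementarily equivalent exactly when $G\times\Z\cong H\times\Z$.

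Less is known when $H$ is arbitrary. O.~Belegradek \cite{Be} described the groups elementarily equivalent to $UT_n(\Z)$. A.~Myasnikov and M.~Sohrabi \cite{MS} treated the Hall completion $N_{r,c}(R)$ of a free nilpotent group over a binomial domain $R$. They showed that the models of its theory are the abelian deformations of the groups $N_{r,c}(S)$ with $S\equiv R$.

The case of a general finitely generated nilpotent group is left open in \cite{MS} and is posed as Problem~2 in \cite{MS2}. The latter paper interprets the action of $\Z$ on all but one of the infinite factors of a central series, and applies this to finitely generated $H$. As a step towards the problem, Sohrabi \cite{So} recently studied rings with finitely generated additive group. He described the models by symmetric cocycles when the largest ring of scalars is bi-interpretable with $\Z$.

\subsection{Results and plan of the paper}

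We solve the problem with no restriction on $G$. Throughout, $G$ is a finitely generated nilpotent group, possibly with torsion. The terminology is explained below. Roughly, a \emph{skew completion} of $G$ is a group lying between $G$ and its Mal'cev completion over a field, whose leading exponents run through rings elementarily equivalent to $\Z$. A subgroup $H\le K$ is \emph{codivisible} if $K=HZ(K)$ and $K/H$ is torsion-free and divisible.

\begin{thm}[Characterization Theorem]\label{A}
Every group $H\equiv G$ is isomorphic to a codivisible subgroup of a skew completion $K$ of $G$. If $Z(G)\le\Is(G')$, then $H\cong K$.
\end{thm}

\begin{thm}\label{B}
If $K$ is a skew completion of $G$ and $H$ is codivisible in $K$, then $G\prec K$ and $H\prec K$. In particular $H\equiv G$.
\end{thm}

The next theorem says when the answer has the shape found in \cite{Be,MS}. Here $\bar C$ is the algebra of operators induced on $[\g,\g]$ by the centroid of the rational Lie algebra $\g$ of $G$.

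\begin{thm}\label{C}
The following are equivalent.
\begin{enumerate}
\item $\bar C$ has no nonzero nilpotent element.
\item Every $H\equiv G$ is isoclinic to a standard completion $G(\bR)$.
\end{enumerate}
If $Z(G)\le\Is(G')$, they are also equivalent to:
\begin{enumerate}
\item[3.] The groups $H\equiv G$ are exactly the abelian deformations of the groups $G(\bR)$.
\end{enumerate}
\end{thm}

For example, all three statements fail for $UT_3(\Z[x]/(x^2))$. Over an arbitrary binomial domain we obtain the following.

\begin{thm}\label{D}
Let $G$ be torsion-free, with $Z(G)\le\Is(G')$ and $\bar C=\Q$. Let $G^R$ be its Hall completion over a binomial domain $R$. Then $H\equiv G^R$ if and only if $H$ is an abelian deformation of $G^S$ for some $S\equiv R$.
\end{thm}

Non-abelian free nilpotent groups have $\bar C=\Q$ by \cite[Theorem 2.2]{MS}. So Theorem~\ref{D} contains Theorems 1.1 and 1.2 of \cite{MS}.

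Theorem~\ref{A} is proved in Section~\ref{s2}, Theorem~\ref{B} in Section~\ref{s3}, and the other two in Section~\ref{s4}. Several ideas come from earlier work. Recovering scalars from a bilinear map is due to Myasnikov \cite{My}, and Lemma~\ref{coord} is a form of the coordinatization in \cite{MS2}. Lemmas~\ref{theta}--\ref{contain} adapt Oger's use of embeddings whose index is prime to a given integer \cite{Og}. Aschenbrenner, Kh\'elif, Naziazeno and Scanlon \cite{AKNS} showed that derivations of nonstandard integers prevent $\Z[x]/(x^2)$ from being bi-interpretable with $\Z$. The main new step here is a lifting theorem for such derivations, which shows that the twists they produce do not change the theory.

\subsubsection{Nilpotent groups and their Lie algebras}

For a group $X$, let $X'$ be the commutator subgroup, and let $\Is(X')$ consist of the elements having a positive power in $X'$. Put
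\[
I(X)=Z(X)\cap\Is(X'),\qquad \Delta(X)=Z(X)/I(X).
\]
For an integer $k$, $X^k$ is the subgroup generated by the $k$th powers. The verbal subgroups $G'$ and $G^k$ have finite width. Hence $X'$, $\Is(X')$, $I(X)$ and $X^k$ are defined by the same parameter-free formulas in all $X\equiv G$. For the same reason, subgroups of finite index in $G$ are definable with parameters.

We regard a nilpotent Lie $\Q$-algebra as a group under the Baker--Campbell--Hausdorff product, so that $x^a=ax$. Square brackets always denote the Lie bracket. Let $T$ be the torsion subgroup of $G$, let $\g$ be the rational Mal'cev completion of $G/T$, and put $\g'=[\g,\g]$. Fix a finite quotient $E=G/G^{N_0}$ into which $T$ injects, with $E=1$ if $T=1$. Then
\[
G\le E\times\g .
\]
A subscript $F$ denotes extension of scalars from $\Q$ to $F$. For $H\le E\times\g_F$, let $\bar H$ be the projection of $H$ to $\g_F$. We use the Mal'cev correspondence \cite{Ha,Se} in the following form.
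\begin{itemize}
\item[(M)] For each rational Lie polynomial $p$ there are $N\ge1$ and a group word $w$ such that $Np=w$ holds identically in nilpotent Lie $\Q$-algebras of class at most that of $\g$. If $p$ has no linear part, then $w$ can be taken to be a product of commutators. The set $\h=\Q\bar H$ is a Lie $\Q$-algebra, and $\h'=\Q\bar H'$.
\end{itemize}
From model theory \cite{Ho} we use the Feferman--Vaught theorem and the pure-injectivity of $\aleph_1$-saturated abelian groups. We also use Frayne's theorem: each model of the theory of a structure embeds elementarily in an ultrapower of that structure.

\subsubsection{The centroid and adapted bases}

Write $\g=\g_0\oplus\g_1\oplus\dots\oplus\g_m$ as a direct sum of ideals, where $\g_0$ is abelian and the other summands are non-abelian and indecomposable. Let $\ep_i$ be the projection onto $\g_i$. For $i\ge1$ we have $Z(\g_i)\subseteq\g_i'$, so $Z(\g)+\g'=\g_0\oplus\g'$. Put
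\[
n=\dim\g,\qquad d=\dim\g_0,\qquad r=n-d-\dim\g'.
\]
Then $\Delta(G)\cong\Z^d$, and $d=0$ if and only if $Z(G)\le\Is(G')$. When $d=0$ the index $i=0$ is to be omitted everywhere.

The \emph{centroid} $C$ is the algebra of linear maps $c:\g\to\g$ with $c[x,y]=[cx,y]$ for all $x,y$. Its elements preserve $\g'$ and $Z(\g)$. Let $\bar c$ be the restriction of $c$ to $\g'$, and put $\bar C=\{\bar c:c\in C\}$. We have
\begin{equation}\label{cent}
cc'[x,y]=[cx,c'y]=c'c[x,y],
\end{equation}
so $\bar C$ is commutative. Also, $\bar c=0$ if and only if $c$ has central image. The same facts hold for $C_F$ acting on $\g_F$. Put
\[
J=\{c\in C:\ \bar c\text{ is nilpotent and }cZ(\g)\subseteq\g'\}.
\]
This is an ideal. If $c\in J$ and $\bar c^{\,k}=0$, then $c^{2k+1}=0$, so $J$ is nilpotent.

Fix a basis $e_1,\dots,e_n$ of $\g$ such that each $e_j$ lies in some summand $\g_{i(j)}$, and such that the spaces $\f_j=\langle e_j,\dots,e_n\rangle$ satisfy
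\[
[\g,\f_j]+J\f_j\subseteq\f_{j+1},\qquad \f_{r+1}=\g_0\oplus\g',\qquad \f_{r+d+1}=\g'.
\]
Such a basis exists. Indeed, $J$ is nilpotent and commutes with $\operatorname{ad}\g$, so the series $\g\supseteq\g_0\oplus\g'\supseteq\g'\supseteq0$ refines to a series of $C$-invariant ideals whose factors are killed by $J$ and $\operatorname{ad}\g$. Each of these ideals is the sum of its projections to the $\g_i$.

The \emph{leading term} of a nonzero vector $\sum a_je_j$ is its first nonzero summand. For $H\le E\times\g_F$ put
\[
H_j=H\cap\bigl(E\times(\f_j)_F\bigr).
\]
The coefficient of $e_j$ is a homomorphism $\lambda_j:H_j\to F$ with kernel $H_{j+1}$. Rescale the basis so that $\lambda_j(G_j)=\Z$. Note that $G_{r+d+1}=\Is(G')$, and that $G'Z(G)$ has finite index in $G_{r+1}$. For all sufficiently divisible $k$, the lattice
\begin{equation}\label{L}
L=\Z ke_1\oplus\dots\oplus\Z ke_n
\end{equation}
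is a Lie subring of $\g$, and $1\times L$ is a subgroup of finite index in $G$.

\subsubsection{Skew completions}

Let $F$ be a field of characteristic zero, and let $\bR=(R_0,\dots,R_m)$ be a tuple of subrings of $F$ with $R_i\equiv\Z$. A \emph{skew completion of $G$ over $\bR$} is a group $H$ such that
\[
G\le H\le E\times\g_F,\qquad H\cap E=T,\qquad \lambda_j(H_j)=R_{i(j)}\quad(1\le j\le n).
\]
The field is only a convenience. By Proposition~\ref{small}, every skew completion can be realized inside the single group $E\times\bigoplus_i\g_i\otimes\Frac R_i$. Generators are given in Corollary~\ref{gens}.

Descending induction on $j$ gives the following principle.
\begin{itemize}
\item[(P)] If $X\le Y\le E\times\g_F$, $X\cap E=Y\cap E$, and $\lambda_j(X_j)=\lambda_j(Y_j)$ for all $j$, then $X=Y$.
\end{itemize}
We usually combine it with the identity $R=\Z+kR$, valid for $R\equiv\Z$.

The \emph{standard completion} $G(\bR)$ is the group generated by $G$ and all $(1,kae_j)$ with $a\in R_{i(j)}$, where $k$ is as in \eqref{L}. Lemma~\ref{adelic} shows that it is a skew completion and does not depend on $k$. If $T=1$ and all $R_i=R$, it is the Hall completion $G^R$, by (P).

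\begin{rem}
Let $R\equiv\Z$, $F=\Frac R$, and let $\delta:R\to F/R$ be a derivation. Then $B=\{a+bx:a\in R,\ b\in\delta(a)\}$ is a subring of $F[x]/(x^2)$, and $UT_3(B)$ is a skew completion of $UT_3(\Z[x]/(x^2))$.
\end{rem}

\subsubsection{Abelian deformations}

Let $f$ be a normalized symmetric $2$-cocycle on $X/\Is(X')$ with values in $I(X)$. An \emph{abelian deformation} of $X$ is a group isomorphic to the set $X$ with a product of the form $x*y=xyf(x,y)$. For $N_{r,c}(R)$ this agrees with the definition in \cite{MS}, because $\operatorname{Ext}$ commutes with finite direct sums.

Groups $H$ and $X$ are \emph{isoclinic} if there are isomorphisms $H/Z(H)\to X/Z(X)$ and $H'\to X'$ compatible with the commutator maps. Passing from $xy$ to $x*y$ changes none of these data, so an abelian deformation of $X$ is isoclinic to $X$. Likewise, a subgroup $H\le K$ with $K=HZ(K)$ is isoclinic to $K$.

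\section{Proof of the characterization theorem}\label{s2}

\subsection{Outline}

We enlarge the centre of $H$ until the group contains an elementary copy of $G$. We then read off the leading exponents inside an ultrapower of $G$. Four lemmas are needed, and they are proved in the next subsection.

\begin{lem}\label{codiv}
Let $H$ be codivisible in $K$. If $K\equiv G$ and $d=0$, then $H=K$. If $d>0$ and one of $H,K$ is elementarily equivalent to $G$, then $H\prec K$.
\end{lem}

\begin{lem}\label{enlarge}
Let $H\prec H^*$ be models of $\Th(G)$. There is a group $Z^+$ with
\[
Z(H)\le Z^+\le Z(H^*),\qquad Z^+\cap I(H^*)=I(H),\qquad Z^+I(H^*)=Z(H^*).
\]
The subgroup $H$ of $HZ^+$ is codivisible and elementary.
\end{lem}

\begin{lem}\label{coord}
There are copies $\mathbf Z_1,\dots,\mathbf Z_m$ of the ring $\Z$, interpreted in $G$ with parameters, such that $G_j$ and $\lambda_j:G_j\to\mathbf Z_{i(j)}$ are definable whenever $i(j)\ne0$.
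\end{lem}

\begin{lem}\label{contain}
Every $H\equiv G$ is codivisible in a group $K$ into which $G$ embeds elementarily.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $K$ from Lemma~\ref{contain}. We may assume that $G\prec K\prec G^*$, where $G^*\le E\times\g_F$ is an ultrapower of $G$ and $F=\Q^*$. By Lemma~\ref{coord} there are rings $R_1,\dots,R_m\prec\Z^*$ with $\lambda_j(K_j)=R_{i(j)}$ whenever $i(j)\ne0$. Put $R_0=\Z^*$.

Apply Lemma~\ref{enlarge} to $K\prec G^*$, and let $K^+=KZ^+$. Codivisibility is transitive, so $H$ is codivisible in $K^+$. Clearly $K^+\cap E=T$. We check that $\lambda_j(K^+_j)=R_{i(j)}$ for every $j$.

For $j\le r$ this holds because $Z^+\le G^*_{r+1}$.

Next, $Z(G)G_{r+d+1}$ has finite index in $G_{r+1}$, so
\[
G^*_{r+1}=G_{r+1}Z(G^*)G^*_{r+d+1}=G_{r+1}Z^+G^*_{r+d+1}.
\]
Hence $\lambda_j(K^+_j)=\Z^*$ for $r<j\le r+d$.

Finally, suppose that $x\in K$, $z\in Z^+$ and $xz\in G^*_{r+d+1}$. Then $x\in G^*_{r+d+1}Z(G^*)$. By elementarity $x=x_1z_1$ with $x_1\in\Is(K')$ and $z_1\in Z(K)$. Now $z_1z\in Z^+\cap I(G^*)=I(K)$, so $xz\in K$. Thus $K^+_j=K_j$ for $j>r+d$.

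So $K^+$ is a skew completion. It is elementarily equivalent to $G$ by Lemma~\ref{enlarge}. If $d=0$, it equals $H$ by Lemma~\ref{codiv}.
\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{codiv}]
We have $H'=K'$, $Z(H)=H\cap Z(K)$ and $Z(K)/Z(H)\cong K/H$. If $K\equiv G$ and $d=0$, then $Z(K)=I(K)$. So $K/H$ is a torsion group, hence trivial.

Let $d>0$. Then $Z(H)$ has an element of infinite order modulo $H'$. This is clear if $H\equiv G$. If it failed with $K\equiv G$, then $\Delta(K)\equiv\Z^d$ would be a quotient of the divisible group $Z(K)/Z(H)$, which is impossible.

We may now assume that the pair $(K,H)$ is $\aleph_1$-saturated. The subgroup $Z(H)$ is pure in $Z(K)$ and is pure-injective. Hence $K=H\times V$ for a $\Q$-vector space $V$. By saturation, $Z(H)$ contains a copy of $\Q$ meeting $H'$ trivially. As $\Q$ is injective, $H$ retracts onto this copy, so $H=Y\times\Q$ for some $Y$. Since $\Q\prec\Q\times V$, the Feferman--Vaught theorem gives $H\prec K$.
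\end{proof}

\begin{proof}[Proof of Lemma~\ref{enlarge}]
If $M\prec M^*$ are models of the theory of a finitely generated abelian group, then $M^*/M$ is torsion-free and divisible. So $I(H^*)/I(H)$ is a divisible subgroup of $Z(H^*)/I(H)$. It meets $Z(H)/I(H)$ trivially, and therefore has a complement $Z^+/I(H)$ containing $Z(H)/I(H)$. The group
\[
HZ^+/H\cong Z^+/Z(H)\cong\Delta(H^*)/\Delta(H)
\]
is torsion-free and divisible, and is trivial if $d=0$. For $d>0$ apply Lemma~\ref{codiv}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{coord}]
Identify the lattice $L$ of \eqref{L} with $1\times L$, and put $b_j=ke_j$. The set $L$ is definable in $G$, and so are its Lie operations, by (M). The subgroup $L\cap\g'$ is definable, since $\sum_j[L,b_j]$ has finite index in it.

Let $\Gamma=\{c\in C:cL\subseteq L\}$. This is an order in $C$ containing the $\ep_i$. Code $c\in\Gamma$ by the tuple $(y_j)=(cb_j)\in L^n$. If $[b_j,b_l]=\sum_s\gamma_{jl}^sb_s$, the codes are exactly the solutions of
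\[
[y_j,b_l]=\sum_s\gamma_{jl}^sy_s\qquad(1\le j,l\le n).
\]
By \eqref{cent}, $\bar c_1\bar c_2=\bar c_3$ if and only if $[c_1b_j,c_2b_l]=[c_3b_j,b_l]$ for all $j,l$. So the ring $\bar\Gamma$ is interpretable.

Let $i\ge1$. The centroid of the indecomposable algebra $\g_i$ is local, hence so is its commutative quotient $\bar\ep_i\bar C$. Thus $\bar\ep_i\bar\Gamma$ modulo its nilradical is an order in a number field. This field is interpretable, and $\Z$ is definable in every number field by J.~Robinson \cite{Ro}. Call the resulting copy $\mathbf Z_i$.

An element $c\in\Gamma$ lies in $a\ep_i+J$, where $a\in\Z$, exactly when the following hold: $\bar\ep_i\bar c$ has residue $a$; $\bar\ep_l\bar c$ is nilpotent for $l\ne i$; and $cb_j\in L\cap\g'$ whenever $i(j)=0$. Hence the set $\Gamma_i=\Gamma\cap(\Z\ep_i+J)$ is definable, and so is the surjection $\Gamma_i\to\mathbf Z_i$, $c\mapsto a$.

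If $i(j)=i$, such an element satisfies $cb_j\equiv ab_j\pmod{\f_{j+1}}$. So if $L\cap\f_{j+1}$ is definable, then
\[
L\cap\f_j=\Gamma_ib_j+(L\cap\f_{j+1})
\]
is definable, together with the restriction of $\lambda_j$ to it. Now use descending induction on $j$. The indices with $i(j)=0$ can be skipped, because $L\cap\f_{r+1}=Z(L)+(L\cap\g')$.

Finally choose $N$ with $G^N\le L$. Then $g\in G_j$ if and only if $g^N\in L\cap\f_j$, and in that case $N\lambda_j(g)=\lambda_j(g^N)$.
\end{proof}

Lemma~\ref{contain} needs two preparations. Fix a finite presentation of $G$ with generating tuple $\mathbf g$.

\begin{lem}\label{theta}
There is a parameter-free formula $\theta(\mathbf x)$, true of $\mathbf g$, all of whose solutions in $G$ generate $G$ modulo $Z(G)$. In every group, $\theta$ is invariant under multiplying the entries of $\mathbf x$ by central elements.
\end{lem}

\begin{proof}
Let $N=|G_{r+1}:G'Z(G)|$. The subgroup $G_{r+1}=\{g:g^N\in G'Z(G)\}$ is definable without parameters. By Lemma~\ref{coord}, for $j\le r$ the subgroup $G_j$ is definable over $\mathbf g$. So is a multiplication on $G_j/G_{j+1}$ which makes it a copy of the ring $\Z$. The unit of this ring is the class of some word $u_j(\mathbf g)$.

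Let $\theta_0(\mathbf x)$ say the following.
\begin{itemize}
\item With $\mathbf x$ in place of $\mathbf g$, these formulas define a normal series from $G$ down to $G_{r+1}$ whose $r$ factors are integral domains, not fields, with units $u_j(\mathbf x)$.
\item The tuple $\mathbf x$ generates the finite group $G/G'G^N$.
\end{itemize}
Suppose that $G\models\theta_0(\mathbf x)$. Each factor is an infinite domain with finitely generated additive group, so it is torsion-free. The ranks add up to $r$, so each factor is infinite cyclic and is generated by its unit. Hence $\langle\mathbf x\rangle G_{r+1}=G$.

The abelian group $G/\langle\mathbf x\rangle G'Z(G)$ is therefore killed by $N$. It is also $N$-divisible, so it is trivial. Since $G$ is nilpotent, $\langle\mathbf x\rangle Z(G)=G$. Let $\theta(\mathbf x)$ say that $\theta_0(\mathbf{xz})$ holds for some tuple $\mathbf z$ of central elements.
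\end{proof}

For $K\equiv G$ and a prime $p$, call a homomorphism $f:G\to K$ \emph{onto modulo $p$} if $f(G)K'K^p=K$. This is a first-order property of the tuple $f(\mathbf g)$.

\begin{lem}\label{elem}
If $K\equiv G$, $K\models\theta(f(\mathbf g))$, and $f$ is onto modulo every prime, then $f$ is an elementary embedding.
\end{lem}

\begin{proof}
Embed $K$ elementarily in an ultrapower $G^*$. Then $f$ is represented by endomorphisms $f_\alpha$ of $G$ with $f_\alpha(G)Z(G)=G$. In particular $f_\alpha(G)\ge G'$. For each $p$, almost all $f_\alpha$ are onto modulo $p$, and for these the group $G/f_\alpha(G)$ is finite of order prime to $p$.

Comparing Hirsch lengths gives $\ker f_\alpha\le T$ for almost all $\alpha$. Almost all $f_\alpha$ also induce surjective, hence injective, endomorphisms of $E$. So almost all $f_\alpha$ are injective.

Their ultraproduct is thus an injective endomorphism of $G^*$ with codivisible image. It is elementary by Lemma~\ref{codiv}, and its restriction to $G$ is $f$.
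\end{proof}

\begin{proof}[Proof of Lemma~\ref{contain}]
Take an $\aleph_1$-saturated $H^*\succ H$, and let $K=HZ^+$ be as in Lemma~\ref{enlarge}. Then $H\prec K$, $Z(K)=Z^+$ and $I(K)=I(H)$. So $\Delta(K)\cong\Delta(H^*)$ is an $\aleph_1$-saturated model of $\Th(\Z^d)$.

The projection $\ep_0$ gives a homomorphism $\nu:G\to\Z^d$ which induces an injection $\nu_0:\Delta(G)\to\Z^d$. Let $e$ be a positive common multiple of $|\operatorname{coker}\nu_0|$ and $|\Is(G'):G'|$.

There is a homomorphism $f:G\to K$ such that $K\models\theta(f(\mathbf g))$, $f(Z(G))\le Z(K)$, and $f$ is onto modulo each $p\mid e$. Indeed, its existence is a sentence, and this sentence is true in $G$. For a homomorphism $\omega:\Z^d\to Z(K)$ put
\[
f_\omega(g)=f(g)\,\omega(\nu(g))^e .
\]
The homomorphism $f_\omega$ has the same three properties. It induces the map
\[
f_0+e\omega_0\nu_0:\Delta(G)\to\Delta(K),
\]
where $f_0$ and $\omega_0:\Z^d\to\Delta(K)$ are induced by $f$ and $\omega$.

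For $p\nmid e$ the map $e\nu_0$ is invertible modulo $p$. So a suitable choice of $\omega_0$ modulo $p$ makes $f_0+e\omega_0\nu_0$ surjective modulo $p$. By the Chinese remainder theorem and saturation, a single $\omega_0$ does this for all $p\nmid e$. Lift it to $\omega$.

Let $p\nmid e$. Since $I(K)^e\le K'$, we have $I(K)\le K'K^p$. Hence $f_\omega(G)K'K^p\ge Z(K)$. In $G$, and therefore in $K$, every solution of $\theta$ generates the group modulo the centre, commutators and $p$th powers. So $f_\omega$ is onto modulo $p$, and Lemma~\ref{elem} applies.
\end{proof}

\section{Derivations and elementary equivalence}\label{s3}

To prove Theorem~\ref{B} we straighten a saturated skew completion, one countable piece at a time. The obstructions are derivations, so we begin with these.

\subsection{Derivations of nonstandard integers}

We use the following theorem of Gabber and Ramero \cite[Theorem 6.5.20]{GR}. \emph{If $V\subseteq W$ is a local inclusion of valuation rings and $\Frac V$ is algebraically closed, then the $W$-module of K\"ahler differentials $\Omega_{W/V}$ is torsion-free.} We need it only in residue characteristic zero.

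\begin{lem}\label{omega}
If $S\prec S'$ are models of the theory of the ring $\Z$, then $\Omega_{S'/S}$ is a torsion-free $S'$-module.
\end{lem}

\begin{proof}
Let $\delta:S'\to M$ be an $S$-derivation, and let $k\ge1$. Write $x\in S'$ as $a+kx_1$ with $a\in\Z$, and put $\delta_1(x)=\delta(x_1)$. This is an $S$-derivation, and it is the only one with $k\delta_1=\delta$. Hence nonzero integers act invertibly on $\Omega_{S'/S}$.

It therefore suffices to consider the localizations at primes $\q$ of $S'$ with $\q\cap\Z=0$. These are the modules $\Omega_{W/V}$, where $V=S_{\q\cap S}$ and $W=S'_{\q}$. Since $S$ and $S'$ are B\'ezout domains, $V$ and $W$ are valuation rings. Both contain $\Q$. Let $v$ be the valuation of $V$ and $\Lambda$ its value group.

Call $\varpi\ne0$ \emph{squarefree} if for every $x$ there is a factorization $\varpi=\varpi_1\varpi_2$ with $\varpi_1\mid x$ and $(\varpi_2,x)=(1)$. For each $k\ge1$, every nonzero element of $\Z$ is a $k$th power times a product of $k$ squarefree elements. The same then holds in $S$. A squarefree $\varpi\in\q\cap S$ remains squarefree in $S'$, and the definition shows that it generates the maximal ideals of both $V$ and $W$. So one of the following holds:
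\begin{enumerate}
\item[(a)] there is no such $\varpi$, and $\Lambda$ is divisible;
\item[(b)] there is such a $\varpi$, and $\Lambda/\Z v(\varpi)$ is divisible.
\end{enumerate}

Replace $V$ and $W$ by compatible strict henselizations. These are faithfully flat, ind-\'etale extensions by valuation rings with the same value groups. In case (b), go on to replace $V$ by $V_\infty=V[\varpi^{1/k}:k\ge1]$, for a compatible system of roots, and $W$ by $W\otimes_VV_\infty$. Both are valuation rings, because $\varpi$ has the least positive value in each of $V$ and $W$.

Each replacement changes $\Omega_{W/V}$ by a faithfully flat extension of scalars, so it suffices to treat the new pair. Now $V$ is henselian, its value group is divisible, and its residue field is algebraically closed of characteristic zero. Hence $\Frac V$ is algebraically closed, and the theorem of Gabber and Ramero applies.
\end{proof}

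\begin{cor}\label{lift}
Let $F$ be a field with a subring $R\equiv\Z$ such that $(F,R)$ is $\aleph_1$-saturated. Let $S\prec S'\prec R$ be countable, and let $N\ge1$. Suppose that $f:S'\to F$ induces an $S$-derivation $S'\to F/N^{-1}R$. Then there is an $S$-derivation $D:S'\to F$ with $D(a)-f(a)\in N^{-1}R$ for all $a$.
\end{cor}

\begin{proof}
By Lemma~\ref{omega} and the B\'ezout property, finitely generated submodules of $\Omega_{S'/S}$ are free. On each of them, the linear map $\Omega_{S'/S}\to F/N^{-1}R$ given by $f$ lifts to $F$. So the countably many conditions on the unknowns $D(a)$ are finitely satisfiable. Apply saturation.
\end{proof}

\subsection{The scalars of a skew completion}

Let $H\le E\times\g_F$ be a skew completion over $\bR$. Put $\h=\Q\bar H$, $A_i=\Q R_i$ and $\g_{\bR}=\bigoplus_i\g_i\otimes A_i\subseteq\g_F$. Define
\[
U=\{c\in C:c\f_j\subseteq\f_{j+1}\text{ for all }j\},\qquad
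O_i=\{c\in F\ep_i+U_F\ep_i:c\g\subseteq\h\}.
\]
For $a\in F$ and $u\in U_F\ep_i$ write $\chi(a\ep_i+u)=a$.

For $i\ge1$, let $P$ be the image of $\Q\ep_i+U\ep_i$ in $\bar C$, and let $B_i$ be the image of $O_i$ in $P_F$. The algebra $P$ depends on $i$. It is commutative and local, with residue field $\Q$. Choose a basis $p_0=\bar\ep_i,p_1,\dots,p_q$ of $P$ such that the spaces $I_k=Fp_k+\dots+Fp_q$ satisfy $I_1I_k\subseteq I_{k+1}$. Lift each $p_k$ to $\tilde p_k\in\Q\ep_i+\ep_iU\ep_i$.

\begin{lem}\label{scal}
\begin{enumerate}
\item There are maps $t_i:A_i\to O_i$ with $\chi t_i=\id$ such that the vectors $t_i(a)x$, for $a\in A_i$ and $x\in\g_i$, span $\h$ over $\Q$.
\item For $i\ge1$, $B_i$ is a ring containing $P$, and $B_i=\sum_k\overline{t_i(A_i)}\,p_k$. In particular, the coefficient of $p_k$ in any element of $B_i\cap I_k$ lies in $A_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\Q$-linear projections $\pi_i:F\to A_i$, and let
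\[
\pi=\bigoplus_i(1\otimes\pi_i):\g_F\to\g_{\bR}.
\]
This is a homomorphism of $\g$-modules. As $\g\subseteq\h$, the algebra $\h$ is a $\g$-submodule of $\g_F$. Since $\lambda_j(H_j)=R_{i(j)}$, the map $\pi$ preserves leading terms on $\h$ and sends $\h$ bijectively onto $\g_{\bR}$. Let $\tau:\g_{\bR}\to\h$ be the inverse.

For $a\in A_i$, the map $x\mapsto\tau(a\ep_ix)$ lies in $\operatorname{Hom}_{\g}(\g,\g_F)=C_F$. Call it $t_i(a)$. Since $\tau$ preserves leading terms, $t_i(a)-a\ep_i\in U_F\ep_i$. This proves (1).

Let $B^+=\{b\in P_F:b\g'\subseteq\h\}$. Since $t_i(a)\tilde p_k\in O_i$, we have
\[
\sum_k\overline{t_i(A_i)}\,p_k\subseteq B_i\subseteq B^+ .
\]
If $b=\sum a_kp_k\in B^+$ and $w\in\g'$, then
\[
bw=\tau\pi(bw)=\sum_kt_i(\pi_ia_k)\,p_kw .
\]
So the three sets are equal. For $c,c'\in O_i$ and $x,y\in\g$ we have $cc'[x,y]=[cx,c'y]\in\h$. Hence $B_iB_i\subseteq B^+=B_i$. The last assertion follows from $\overline{t_i(a)}\,p_k\equiv ap_k\pmod{I_{k+1}}$.
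\end{proof}

\subsection{Straightening a saturated skew completion}

Being a skew completion is a first-order property of the structure $(F,\bR,H)$. In this subsection we assume that this structure is $\aleph_1$-saturated.

Each of $A_i$, $O_i$, $B_i$ and $B_i\cap I_k$ is a countable union of definable sets. Call a subset of such a union $Y$ \emph{bounded} if it lies in a definable subset of $Y$. Call a function bounded if its image is bounded. We use three facts, which follow from the definition and saturation.
\begin{itemize}
\item A bounded subset of $A_i$ lies in some $N^{-1}R_i$. A bounded subset of $O_i$ lies in some set $\{c:Nce_j\in\bar H\text{ for all }j\}$.
\item A definable map taking one such union into another takes bounded sets to bounded sets.
\item If that map is onto, every bounded set lies in the image of a bounded set.
\end{itemize}

Let $\bS=(S_i)$, where each $S_i\prec R_i$ is countable. A \emph{chart over $\bS$} is a family of bounded additive maps $s_i:S_i\to O_i$ such that $s_i(1)=\ep_i$ and $\chi s_i=\id$, and such that $\bar s_i:S_i\to B_i$ is a ring homomorphism for $i\ge1$. There is a trivial chart over $(\Z,\dots,\Z)$.

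\begin{lem}\label{extend}
If $S_i\prec S_i'\prec R_i$ are countable, then every chart over $\bS$ extends to a chart over $\bS'$.
\end{lem}

\begin{proof}
Each index $i$ can be treated separately, so we drop it from the notation.

\emph{Step 1: extending the ring homomorphism when $i\ge1$.} We construct bounded functions $b_k:S'\to B$, for $1\le k\le q+1$, with three properties: $b_k$ extends $\bar s$; $b_k(a)\equiv a\pmod{I_1}$; and $b_k$ is a ring homomorphism modulo $I_k$. The function $b_1$ exists because $B\to A$ is onto.

Suppose that $b=b_k$ is given, where $k\le q$. The homomorphism $S'\to P_F/I_k$ sends nonzero elements to units, so it extends to $\Frac S'$. Similarly $\bar s$ extends to $\Frac S$. A field extension of characteristic zero is formally smooth. So there is a ring homomorphism $\phi:S'\to P_F/I_{k+1}$ which lifts $b\bmod I_k$ and agrees with $\bar s$ on $S$. Write
\[
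b(a)\equiv\phi(a)+f(a)p_k\pmod{I_{k+1}},
\]
where $f:S'\to F$ vanishes on $S$. Modulo $I_{k+1}$ we have
\begin{align*}
b(a+a')-b(a)-b(a')&\equiv\bigl(f(a+a')-f(a)-f(a')\bigr)p_k,\\
b(aa')-b(a)b(a')&\equiv\bigl(f(aa')-af(a')-a'f(a)\bigr)p_k .
\end{align*}
The left sides range over a bounded subset of $B\cap I_k$. By Lemma~\ref{scal}, the coefficients on the right all lie in $N^{-1}R$ for a single $N$.

Corollary~\ref{lift} gives an $S$-derivation $D:S'\to F$ congruent to $f$ modulo $N^{-1}R$. Choose a bounded function $\ell:N^{-1}R\to B$ with $\ell(a)\equiv a\pmod{I_1}$ and $\ell(0)=0$. Put
\[
b_{k+1}(a)=b(a)+\ell\bigl(D(a)-f(a)\bigr)p_k .
\]
This function is bounded and extends $\bar s$. Modulo $I_{k+1}$ it equals the ring homomorphism $\phi+Dp_k$. At the end we obtain a bounded ring homomorphism $b_{q+1}:S'\to B$.

\emph{Step 2: lifting it additively to $O$.} To include $i=0$, use in that case the surjection $\chi:O\to A$ in place of $O\to B$, and the inclusion $S'\to A$ in place of $b_{q+1}$. In all cases the kernel $M$ of the surjection consists of maps with central image.

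Choose a bounded function $c:S'\to O$ which lifts $b_{q+1}$ and extends $s$. For some $N$ it is additive modulo
\[
M_N=\{u\in M:Nue_j\in\bar H\text{ for all }j\}.
\]
The set $M_N$ is definable. It is a group, because $\bar H\cap Z(\g_F)$ is an additive group.

Since $S'/S$ is torsion-free, any finite subset of $S'$ lies in a subgroup $S\oplus\Z a_1\oplus\dots\oplus\Z a_l$. Extend $s$ additively to this subgroup by sending $a_h$ to $c(a_h)$. The extension is congruent to $c$ modulo $M_N$. By saturation, $s$ has an additive extension to all of $S'$ which is congruent to $c$ modulo $M_N$. This extension is bounded and lifts $b_{q+1}$.
\end{proof}

A chart defines a $\Q$-linear map $\sigma:\g_{\bS}\to\h$ by
\[
\sigma(ax)=s_i(a)x\qquad(a\in S_i,\ x\in\g_i).
\]
For $x\in\g_i$ and $y\in\g_l$ we have $[s_i(a)x,s_l(a')y]=s_i(a)s_l(a')[x,y]$. This is zero unless $i=l\ge1$, and then it equals $s_i(aa')[x,y]$. So $\sigma$ is a Lie homomorphism. It fixes $\g$ and preserves leading terms. Hence $\tilde\sigma=\id_E\times\sigma$ is a group embedding which fixes $G$.

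\begin{lem}\label{image}
We have $\tilde\sigma^{-1}(H)=G(\bS)$. Every $h\in H$ lies in the image of the embedding given by some extension of the chart.
\end{lem}

\begin{proof}
By boundedness there is $N$ with $Ns_i(a)e_j\in\bar H$ for all $i,a,j$. Taking $|E|$th powers gives $(1,N|E|s_i(a)e_j)\in H$. So $G(\bS)\le\tilde\sigma^{-1}(H)$. The values of $\lambda_j$ on the larger group lie in $R_i\cap\Q S_i=S_i$, where $i=i(j)$. Now (P) gives equality.

If $h\in H_j$, use Lemma~\ref{extend} to arrange that $\lambda_j(h)\in S_{i(j)}$. Then $h\in\tilde\sigma(G(\bS))H_{j+1}$. Descending induction on $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $H$ and $\tilde H$ be two saturated skew completions, over $\bR$ and $\tilde\bR$. Consider a chart of $H$ over $\bS$, a chart of $\tilde H$ over $\tilde\bS$, and ring isomorphisms $S_i\to\tilde S_i$. By Lemma~\ref{image} these data give an isomorphism between subgroups of $H$ and $\tilde H$ which fixes $G$. The trivial charts give one such map.

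These maps form a back-and-forth system. Given $h\in H$, extend the first chart so that its image contains $h$. The maps $S_i\to\tilde S_i$ are partial elementary maps from $R_i$ to $\tilde R_i$. By saturation they extend to elementary embeddings of the enlarged countable rings into $\tilde R_i$. Extend the second chart to their images by Lemma~\ref{extend}. The other direction is symmetric.

So $H$ and $\tilde H$ are elementarily equivalent over $G$. The group $G$ is itself a skew completion. Applying this to saturated extensions of $G$ and $K$ gives $G\prec K$. Codivisible subgroups of $K$ are then elementary by Lemma~\ref{codiv}.
\end{proof}

\subsection{Generators and the choice of the field}

We now drop the saturation assumption. Let $H$ be any skew completion over $\bR$.

\begin{cor}\label{gens}
There are operators $c_i(a)\in a\ep_i+U_F\ep_i$, for $a\in R_i$, with the following property. For all sufficiently divisible $k$, the group $H$ is generated by $G$ and the elements $(1,kc_{i(j)}(a)e_j)$ with $a\in R_{i(j)}$.
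\end{cor}

\begin{proof}
In a saturated extension, $R_i$ lies in the image under $\chi$ of a bounded subset of $O_i$. So, for one fixed $k$, every $a\in R_i$ admits some $c\in a\ep_i+U_F\ep_i$ with $(1,kce_j)\in H$ for all $j$. This statement is first-order, so it holds in the original structure. Now apply (P).
\end{proof}

\begin{prop}\label{small}
Put $F_i=\Frac R_i$ and $\tilde\g=\bigoplus_i\g_i\otimes F_i$. Then $H$ is isomorphic over $G$ to a skew completion contained in $E\times\tilde\g$.
\end{prop}

\begin{proof}
For $i\ge1$, localize $B_i$ inside $P_F$ at the elements outside $I_1$. The result $\tilde B$ is a local $\Q$-algebra with residue field $F_i$. Its maximal ideal is nilpotent and is generated by $p_1,\dots,p_q$. So there is a coefficient field $\bar s_i:F_i\to\tilde B$, and $\tilde B=\sum_k\bar s_i(F_i)p_k$.

Lift $\bar s_i$ to a $\Q$-linear map $s_i:F_i\to F\ep_i+U_F\ep_i$ with $s_i(1)=\ep_i$, and put $s_0(a)=a\ep_0$. As before, these maps define a Lie embedding $\sigma:\tilde\g\to\g_F$ which fixes $\g$ and preserves leading terms. Since $B_i\subseteq\tilde B$, Lemma~\ref{scal}(1) gives $\h\subseteq\sigma(\tilde\g)+Z(\g_F)$.

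Write $F=F_i\oplus F_i^\perp$ over $\Q$, and put $Z^\perp=\bigoplus_iZ(\g_i)\otimes F_i^\perp$. The map $x+z\mapsto\sigma(x)+z$ on $\tilde\g\oplus Z^\perp$ is a Lie homomorphism preserving leading terms. It is therefore injective and maps $Z(\g_F)$ onto itself. So its image contains $\h$.

Define $\psi(\sigma(x)+z)=x$. This Lie homomorphism fixes $\g$. It preserves leading terms on $\h$, because their coefficients lie in the corresponding fields $F_i$. Hence $\id_E\times\psi$ is the required isomorphism.
\end{proof}

\section{When abelian deformations suffice}\label{s4}

\subsection{Recognizing abelian deformations}

Put $Z_F=1\times Z(\g_F)$. The first part of the next lemma is the argument of \cite[Section 3]{MS}.

\begin{lem}\label{deform}
\begin{enumerate}
\item An abelian deformation of a group $X$ is elementarily equivalent to $X$.
\item Let $d=0$. Suppose that $H,X\le E\times\g_F$ satisfy $HZ_F=XZ_F$ and $H_{r+1}=X_{r+1}=\Is(X')$. Then $H$ is an abelian deformation of $X$.
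\end{enumerate}
\end{lem}

\begin{proof}
(1) Pass to an $\aleph_1$-saturated extension of $(X,\Is(X'),f)$. There $f$ is a symmetric cocycle on a torsion-free abelian group with values in a pure-injective group. So $f(x,y)=\phi(x)\phi(y)\phi(xy)^{-1}$ for some function $\phi$. The map $x\mapsto x\phi(x)$ is an isomorphism between the two products.

(2) For $x\in X$ choose $\phi(x)\in Z_F$ with $x\phi(x)\in H$. We can make $\phi(x)$ depend only on $xX_{r+1}$, with $\phi(1)=1$. Since $Z(\g)\subseteq\g'$, we have $H\cap Z_F=X\cap Z_F\le I(X)$. It follows that $x\mapsto x\phi(x)$ is a bijection $X\to H$. The product of $H$ pulls back to $xyf(x,y)$, where $f(x,y)=\phi(x)\phi(y)\phi(xy)^{-1}\in H\cap Z_F$.
\end{proof}

\subsection{A model which is not an abelian deformation}

Let $\A=\hat\Z\otimes\Q$ be the ring of finite adeles. For $R\equiv\Z$, the isomorphisms $R/kR\cong\Z/k\Z$ give a ring homomorphism $\Q R\to\A$, $a\mapsto\hat a$. The preimage of $\hat\Z$ is $R$. Let $\hat G$ be the closure of $G$ in $E\times\g_\A$.

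\begin{lem}\label{adelic}
Let $\rho:\g_{\bR}\to\g_\A$ be a homomorphism of Lie $\Q$-algebras which fixes $\g$ and satisfies
\[
\rho(ae_j)\equiv\hat ae_j\pmod{(\f_{j+1})_\A}.
\]
Then $H_\rho=(\id_E\times\rho)^{-1}(\hat G)$ is a skew completion over $\bR$, and $\Q\bar H_\rho=\g_{\bR}$. For the map $\rho_0(ae_j)=\hat ae_j$ we get $H_{\rho_0}=G(\bR)$.
\end{lem}

\begin{proof}
Let $\hat L=L\otimes\hat\Z$. The group $\hat G=G(1\times\hat L)$ is compact and open, and it meets $E\times\g$ in $G$. Hence $H_\rho\cap E=T$ and $\Q\bar H_\rho=\g_{\bR}$.

Since $\Q$ is dense in $\A$, the group $G_j$ is dense in $\hat G_j$. So $\lambda_j(\hat G_j)=\hat\Z$, and $\lambda_j((H_\rho)_j)\subseteq R_{i(j)}$. Conversely, let $a\in R_{i(j)}$. For some $g\in E$, the set of $y\in(\f_{j+1})_\A$ with $(g,\rho(ae_j)+y)\in\hat G$ is nonempty and open. It contains some $y\in\f_{j+1}$, and then $(g,ae_j+y)\in H_\rho$.

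Finally, $G(\bR)\le H_{\rho_0}$, and (P) gives equality.
\end{proof}

\begin{prop}\label{exotic}
If $\bar C$ has a nonzero nilpotent element, then some countable $H\equiv G$ is not isoclinic to any standard completion of $G$.
\end{prop}

\begin{proof}
\emph{The construction.} Choose $c\in C$ with $\bar c\ne0$ and $\bar c^{\,2}=0$. Replacing $c$ by $c(1-\ep_0)$, we may assume that $c\in J$. Fix a prime $p$, and let $a_p$ denote the $p$-component of $\hat a$.

By compactness there are a countable ring $R\equiv\Z$ and $b\in R$ with $b_p$ transcendental over $\Q$. Let $\kappa$ be the field of all elements of $\Q_p$ that are algebraic over $\Q(a_p:a\in R)$. It is countable. So there is a derivation $\partial$ of the field $\Q_p$ with $\partial(b_p)\notin\kappa$.

Take all $R_i=R$, regard $\Q_p$ as an ideal of $\A$, and put
\[
\rho(ax)=\hat ax+\partial(a_p)\,cx\qquad(a\in\Q R,\ x\in\g).
\]
This is a Lie homomorphism, by \eqref{cent} and $\bar c^{\,2}=0$. It commutes with $c$. By Lemma~\ref{adelic} and Theorem~\ref{B}, the group $H=H_\rho$ is elementarily equivalent to $G$.

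Suppose that $H$ is isoclinic to $X=G(\bS)$, for some rings $S_i\equiv\Z$. The Lie algebras of these groups are $\h=\g_{\bR}$ and $\mathfrak x=\g_{\bS}$. The isomorphism $H'\to X'$ induces an isomorphism $\beta:\h'\to\mathfrak x'$.

\emph{Completing $\beta$.} Let $e=|\Is(G'):G'|$. If $y\in\h'$ and $\rho(y)\in e\hat L$, then $(1,y/e)\in\Is(H')$, so $y\in\bar H'$. Also, $\rho(\bar H')$ lies in a compact set. So the sets $l\bar H'$, for $l\ge1$, form a base of neighbourhoods of $0$ in the topology that $\rho$ induces on $\h'$. The same holds for $X$ and $\rho_0$.

Thus $\beta$ is a homeomorphism. It extends to the Hausdorff completions, both of which are $\g'_\A$. The extension is $\A$-linear, by the density of $\Q$. From now on, let $\rho$ and $\rho_0$ denote the $p$-components of these maps. We have obtained a $\Q_p$-linear automorphism $\hat\beta$ of $\g'_{\Q_p}$ with
\[
\hat\beta\rho=\rho_0\beta\quad\text{on }\h'.
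\]

\emph{Claim: if $i\ge1$ and $a\in S_i$, then $a_p\in\kappa$.} Consider the operator $\phi=\beta^{-1}(a\ep_i)\beta$ on $\h'$. We first show that it commutes with $c$.

For $x\in\bar H$ and $x'\in\bar X$, write $x\sim x'$ if they are projections of elements whose central cosets correspond under the isoclinism. By (M), $x\sim x'$ and $y\sim y'$ imply $\beta[x,y]=[x',y']$. Given $x\sim x'$, choose $l\ge1$ with $la\ep_ix'\in\bar X$, and then choose $x_1\sim la\ep_ix'$. We get $l\phi[x,y]=[x_1,y]$ for all $y\in\h$. Applying this to $cy$ and to $y$ gives $\phi c[x,y]=c\phi[x,y]$, as required.

The $\Q_p$-linear operator $\hat\phi=\hat\beta^{-1}(a_p\ep_i)\hat\beta$ satisfies $\hat\phi\rho=\rho\phi$. So it commutes with $c$, and
\[
\hat\phi(\g')\subseteq\rho(\h')\subseteq\g'_\kappa+c\g'_{\Q_p}.
\]
On $\g'_{\Q_p}/c\g'_{\Q_p}$ it therefore has a matrix over $\kappa$. Since $c$ maps this quotient equivariantly onto $c\g'_{\Q_p}$, all eigenvalues of $\hat\phi$ are algebraic over $\kappa$. One of them is $a_p$, and the claim follows.

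By the claim, $\hat\beta\rho(\h')=\rho_0(\mathfrak x')\subseteq\g'_\kappa$. As $\g'\subseteq\rho(\h')$, the map $\hat\beta$ is defined over $\kappa$. Hence $\rho(\h')\subseteq\g'_\kappa$. But for $w\in\g'$ with $cw\ne0$, the vector $\rho(bw)=b_pw+\partial(b_p)cw$ does not lie in $\g'_\kappa$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Proposition~\ref{exotic} gives (2)$\Rightarrow$(1). Abelian deformations preserve the isoclinism class, so (3)$\Rightarrow$(2).

Assume (1). Then every element of $U$ kills $\g'$ and has central image. Let $K$ be a skew completion over $\bR$, and let $X=G(\bR)$. The generators of $K$ in Corollary~\ref{gens} are congruent modulo $Z_F$ to the generators $(1,kae_j)$ of $X$. They are equal to them when $e_j\in\g'$. Hence $KZ_F=XZ_F$, and (P) gives
\[
K_{r+d+1}=X_{r+d+1}=\Is(X').
\]
So $K$ and its codivisible subgroups are isoclinic to $X$. By Theorem~\ref{A} this proves (2). If $d=0$, then (3) follows from Lemma~\ref{deform} and Theorems~\ref{A} and~\ref{B}.
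\end{proof}

\subsection{Hall completions over binomial domains}

Let $G$ be as in Theorem~\ref{D}. Choose $u_j\in G_j$ with $\lambda_j(u_j)=1$, and write $[u_j,u_l]=\sum_s\gamma_{jl}^su_s$ in $\g$. For a binomial domain $R$ with fraction field $F$, we have
\[
X=G^R=\{u_1^{a_1}\cdots u_n^{a_n}:a_j\in R\}\le\g_F .
\]
This group lies between $\bigoplus kRe_j$ and $\bigoplus k^{-1}Re_j$, for some $k$ independent of $R$.

By (M), equations between rational Lie polynomials in elements of $X$ are first-order. So $X_{r+1}=\Is(X')$ is definable without parameters. Indeed, for a suitable fixed $N$, it is the set of $x$ such that $Nx$ is a sum of $n$ brackets of elements of $X$.

For $\mathbf v\in X^n$, let $Y(\mathbf v)$ be the set of $\mathbf y\in X^n$ with
\begin{equation}\label{Y}
[y_j,v_l]=\sum_s\gamma_{jl}^sy_s\qquad(1\le j,l\le n).
\end{equation}
The members of $Y(\mathbf u)$ are the tuples $(cu_j)\in X^n$ with $c\in C_F$. Here $\bar c$ is a scalar $a$, and $a\in R$ because $y_n=u_n^a\in X$. Every $a\in R$ occurs, and
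\begin{equation}\label{Yu}
y_j\in u_j^aZ(X)\quad(j\le r),\qquad y_j=u_j^a\quad(j>r).
\end{equation}
So $\mathbf u$ satisfies the parameter-free formula $\mathit{Basis}(\mathbf v)$ which states the following.
\begin{enumerate}
\item[(a)] $\mathbf v\in Y(\mathbf v)$, and $v_1,\dots,v_r\notin X_{r+1}$.
\item[(b)] For $\mathbf y\in Y(\mathbf v)$, if one of $y_1,\dots,y_r$ lies in $X_{r+1}$, then all of them do.
\item[(c)] Each element of $X/X_{r+1}$ is uniquely a sum of $r$ terms, the $j$th being the class of the $j$th coordinate of a member of $Y(\mathbf v)$.
\item[(d)] For $\mathbf y,\mathbf y'\in Y(\mathbf v)$ there is $\mathbf y''\in Y(\mathbf v)$ with $[y_j,y'_l]=[y''_j,v_l]$ for all $j,l$.
\end{enumerate}

\begin{lem}\label{basis}
Every solution $\mathbf v$ of $\mathit{Basis}$ in $X$ is the image of $\mathbf u$ under an automorphism of $X$.
\end{lem}

\begin{proof}
By (a), the assignment $u_j\mapsto v_j$ defines an $F$-linear Lie endomorphism $f$ of $\g_F$ with $f(X)\le X$.

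Consider the $F$-space of all solutions of \eqref{Y} in $\g_F^n$, and its first $r$ coordinate maps to $\g_F/\g'_F\cong F^r$. Clearing denominators in (b) and (c) shows that these maps have a common kernel, and that $F^r$ is the direct sum of their images. So each has rank one, and $v_1,\dots,v_r$ is a basis modulo $\g'_F$. Hence $f$ is an automorphism of $\g_F$.

It follows that $Y(\mathbf v)$ consists of the tuples $(cv_j)\in X^n$ with $c\in C_F$. Let $\mathfrak a\subseteq F$ be the set of scalars $\bar c$ that occur. By (c), $R^r=X/X_{r+1}=\bigoplus_{j\le r}\mathfrak av_j$. So $\mathfrak av_j=R^r\cap Fv_j$ is a direct summand of $R^r$, and $\mathfrak a$ is an invertible fractional ideal. We have $1\in\mathfrak a$ by (a) and $\mathfrak a^2\subseteq\mathfrak a$ by (d). Therefore $\mathfrak a=R$, and $f$ is bijective on $X/X_{r+1}$.

Intersect $X$ with the lower central series of $\g_F$. The factors are free $R$-modules of finite rank. On each of them, the eigenvalues of $f$ are products of its eigenvalues on the first factor. So the determinant is an element of $R$ whose inverse is integral over $R$, that is, a unit. Hence $f(X)=X$.
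\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Hall's polynomials interpret $G^S$ in $S$ uniformly. Together with Lemma~\ref{deform}(1), this proves sufficiency.

Let $H\equiv G^R$. Replacing $R$ by an ultrapower, we may assume that $H\prec X=G^R$. The subgroup $H$ contains a solution of $\mathit{Basis}$. By Lemma~\ref{basis} we may assume that this solution is $\mathbf u$.

The map $a\mapsto u_n^a$ identifies $R$ with a ring definable over $\mathbf u$, whose multiplication is given by the equations in (d). So $S=\{a:u_n^a\in H\}$ is an elementary subring of $R$. By \eqref{Yu}, the maps $u_n^a\mapsto u_j^aZ(X)$ for $j\le r$ and $u_n^a\mapsto u_j^a$ for $j>r$ are definable over $\mathbf u$.

By elementarity, for every $a\in S$ the group $H$ meets $u_j^aZ(X)$, and it contains $u_j^a$ when $j>r$. Also by elementarity, every element of $H$ is a product of $n$ such elements, and for elements of $H_{r+1}$ only the indices $j>r$ are needed. Thus $HZ_F=G^SZ_F$ and $H_{r+1}=(G^S)_{r+1}$. Apply Lemma~\ref{deform}(2).
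\end{proof}

\end{document}
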